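\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[parfill]{parskip}
\usepackage[margin=2.5cm]{geometry}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{exmp}[thm]{Example}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{notat}[thm]{Notation}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\eps}{\epsilon}
\newcommand{\delbar}{\bar\partial}
\newcommand{\scal}{\mathsf{scal}}
\newcommand{\conj}{\mathrm{conj}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Monopole invariants for quotients of real algebraic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a real K\"ahler surface with real points. We prove that its quotient by conjugation has vanishing Seiberg-Witten invariants when $p_g\ge2$, and that $\chi(X(\bbR))\le\sigma(X)$ when the quotient is spin. This new restriction on the topology of real algebraic surfaces fails for real symplectic $4$-manifolds.
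\end{abstract}
\maketitle

\section{Introduction}
A \emph{real surface} is a pair $(X,\iota)$, where $X$ is a compact connected K\"ahler surface and $\iota$ is an anti-holomorphic involution. The main examples are nonsingular projective surfaces defined over $\bbR$. The \emph{real locus} $R$ is the fixed set of $\iota$. It is a closed surface, possibly disconnected and nonorientable. We call it \emph{characteristic} if its class in $H_2(X;\bbZ/2)$ is dual to $w_2(X)$.

The \emph{quotient} $Y=X/\iota$ has two structures. It is a \emph{bifold} in the sense of Kronheimer and Mrowka \cite{KM}, with cone angle $\pi$ along $R$. It is also a closed smooth $4$-manifold, which we always orient so that $p:X\to Y$ has positive degree. Foams appear when two real structures commute. For instance, a nonsingular real plane curve $C$ gives the \emph{Arnold foam}
\[
\Sigma_C=\RP^2\cup C/\conj\ \subset\ \CP^2/\conj=S^4,
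\]
whose seams are the real components of $C$.

Donaldson \cite{Don} drew attention to the quotients $Y$ as a possible source of new $4$-manifolds. Akbulut \cite{Akb} and Finashin \cite{Fin} showed that many of them are connected sums of copies of $\pm\CP^2$ or of $S^2\times S^2$. This is not always so: Finashin and Shustin \cite{FS} found simply connected spin quotients of signature $16k$ for every $k>0$. Two questions remain when $R\neq\emptyset$. Can $Y$ have nonzero Seiberg-Witten invariants? Can it be spin with negative signature?

For the first question, Wang \cite{Wang} proved vanishing when $R$ is empty, $K_X^2>0$ and $b^+(X)>3$. The adjunction inequality gives vanishing when $R$ has an orientable component of genus at least two; see \cite{CJ}. To our knowledge, the general case of the first question was open, as was the second question. We answer both in the negative.

Our starting point is Li's monopole theory for foams \cite{Li}, in which each facet carries either a conjugate-linear or a complex-linear holonomy. The conjugate-linear lifts of $\iota$ give real Seiberg-Witten theory \cite{TW}, which detects exotic involutions \cite{Bar,JT}. The invariants of $Y$ are closer to the complex-linear case. However, there is no complex-linear lift if $R$ is nonorientable. In any case, a spinor on the smooth manifold $Y$ is not a bifold spinor, since its pull-back to $X$ has holonomy $-1$ around $R$.

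That holonomy is our main tool. It forces spinors of finite energy to vanish along $R$. On a K\"ahler surface the spinors in question give holomorphic $2$-forms, and a holomorphic form that vanishes along $R$ is zero.

\subsection{Statement of the results}
In the following three theorems, $(X,\iota)$ is a real surface with $R\ne\emptyset$. We write $p_g$ for the geometric genus of $X$ and $\sigma$ for the signature. Recall that
\begin{equation}\label{eq:top}
b^+(Y)=p_g,\qquad \sigma(Y)=\tfrac12\bigl(\sigma(X)-\chi(R)\bigr).
\end{equation}

\begin{thm}\label{thm:sw}
If $p_g\ge2$, then all Seiberg-Witten and Bauer-Furuta invariants of $Y$ vanish. For any $p_g$, if the oriented manifold $Y$ admits a symplectic form, then it is a rational or ruled surface, possibly blown up.
\end{thm}

\begin{thm}\label{thm:spin}
If $Y$ is spin, then $\sigma(Y)\ge0$. Equivalently,
\[
\chi(R)\le\sigma(X).
\]
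In particular, this inequality holds whenever $H_1(X;\bbZ/2)=0$ and $R$ is connected and characteristic.
\end{thm}

Together with \cite{FS}, this shows that the signatures of spin quotients with $R\neq\emptyset$ are exactly $0,16,32,\dots$.

Theorem~\ref{thm:spin} is also a prohibition of the kind asked for in Hilbert's sixteenth problem (see \cite{DK} for a survey). For example, a connected characteristic surface of degree $d$ in $\RP^3$ satisfies
\[
\chi(R)\le \tfrac13d(4-d^2).
\]
In degree five such a surface must be $\#_{37}\RP^2$, and in degree six it must have genus $33$. The inequality cannot be derived from the topology of the involution, since it fails for anti-symplectic involutions (Example~\ref{ex:symp}).

The inequality is the case $c=0$ of a statement that applies to every real surface with real points. Let $R_1,\dots,R_m$ be the orientable components of $R$. Orient them, and let $[R_j]\in H^2(Y;\bbZ)$ be the dual classes.

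\begin{thm}\label{thm:index}
Let $c\in H^2(Y;\bbZ)$ be a lift of $w_2(Y)$. Suppose that there are real numbers $\theta_j$ with $|\theta_j|<\frac12$ such that
\[
p^*\Bigl(c-\sum_j\theta_j[R_j]\Bigr)\in H^{1,1}(X).
\]
Then $c^2\le\sigma(Y)$.
\end{thm}

The constant $\frac12$ is optimal, and the assumption $R\ne\emptyset$ is necessary (Example~\ref{ex:k3}).

Finally, we compute Li's evaluation \cite[Section~6]{Li} on Arnold foams. Suppose that $C=\{P=0\}$ has even degree and has real points, and let $B_\pm=\{\pm P\ge0\}\subset\RP^2$. The surfaces $\mathfrak A_\pm=B_\pm\cup C/\conj$ in $S^4$ are the \emph{Arnold surfaces} of $C$.

\begin{thm}\label{thm:foam}
If $\deg C\ge8$, then the monopole evaluations of $\mathfrak A_+$ and $\mathfrak A_-$ vanish. So does the evaluation of $\Sigma_C$, for every $1$-set for which it is defined. These statements hold for any choice of dots.
\end{thm}

\subsection{Organization of the paper}
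Section~\ref{sec:smooth} constructs smooth metrics that approximate the bifold metric. Section~\ref{sec:analysis} proves two estimates for spinors. We apply them to the Seiberg-Witten equations in Section~\ref{sec:sw} and to the Dirac operator in Section~\ref{sec:index}. Section~\ref{sec:foam} treats Arnold foams. Sections~\ref{sec:examples} and~\ref{sec:remarks} contain examples and remarks.

\section{Bifold singularities and their smoothings}\label{sec:smooth}
\subsection{Real surfaces}
Fix a K\"ahler form $\omega$ with $\iota^*\omega=-\omega$, which exists by averaging. The metric $g$ is then $\iota$-invariant, and $R$ is a totally geodesic Lagrangian surface. Unless stated otherwise, $R\ne\emptyset$. Let $r$ be the distance to $R$.

A holomorphic $2$-form $\Omega$ is \emph{real} if $\iota^*\Omega=\bar\Omega$. These forms make up a real vector space of dimension $p_g$, and their real parts are the invariant self-dual harmonic forms. This gives the first formula in \eqref{eq:top}. The second follows from the $G$-signature theorem and $R\cdot R=-\chi(R)$.

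Fix a smooth function $\lambda:\bbR\to[0,1]$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$.

\begin{lem}\label{lem:unique}
Let $\psi$ be a holomorphic $2$-form on $X\setminus R$ with $\int|\psi|/r^2<\infty$. Then $\psi=0$.
\end{lem}
\begin{proof}
We have $|d\lambda(r/\delta)|\le C\delta/r^2$. Thus $\delbar(\lambda(r/\delta)\psi)\to0$ in $L^1$ as $\delta\to0$. So $\psi$ is $\delbar$-closed as a current on $X$, and it extends holomorphically. The function $r^{-2}$ is not integrable near any point of $R$, so the extension vanishes at every point of $R$. In suitable holomorphic coordinates $R$ is $\bbR^2\subset\mathbb C^2$. Hence $\psi=0$.
\end{proof}

\subsection{Smoothing the metric}
Rounding a cone of angle less than $2\pi$ creates positive curvature; compare \cite{LeB,LM}. We need an explicit version of this construction.

Use the exponential map to identify a neighbourhood $\{r\le r_1\}$ of $R$ with a disc bundle $\varpi:N\to R$. The involution acts by $-1$ on the fibres. Let $h=g|_R$, and let $\vartheta$ be the angular form of the normal connection, defined locally up to sign. Set
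\[
g_0=\varpi^*h+dr^2+r^2\vartheta^2 .
\]
This is a smooth invariant metric on $N$. Since $R$ is totally geodesic, $g$ and $g_0$ have the same $1$-jet along $R$.

Choose a smooth concave function $f:[\frac14,\infty)\to[0,\infty)$ with $f(t)=2t-\frac12$ near $t=\frac14$ and $f(t)=t$ for $t\ge1$. For small $\eps>0$, put
\[
f_\eps(r)=\eps f(r/\eps),\qquad K_\eps=-f_\eps''/f_\eps\ge0.
\]

\begin{defn}
Let $Y_\eps$ be obtained from $\{r\ge\eps/4\}/\iota$ by collapsing each normal circle in the boundary to a point. Give it the metric
\[
g_\eps=\begin{cases}
g, & r\ge2\eps,\\
g_0+\lambda(r/\eps)(g-g_0), & \eps\le r\le2\eps,\\
\varpi^*h+dr^2+f_\eps(r)^2\vartheta^2, & \eps/4\le r\le\eps.
\end{cases}
\]
\end{defn}

In the quotient, $\vartheta$ has period $\pi$ on the normal circles. As $f_\eps'(\eps/4)=2$, the metric $g_\eps$ is smooth. A radial reparametrization identifies $Y_\eps$ with $Y$.

\begin{notat}
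In estimates, $C$ denotes a constant independent of $\eps$, and $O(1)$ denotes a tensor bounded pointwise by such a constant. Norms $\|\cdot\|_q$ are $L^q$ norms on $Y_\eps$. For $x\in R$, let $D(x,\rho)\subset Y_\eps$ be the disc $\{r\le\rho\}$ in the fibre over $x$.
\end{notat}

On $\{r\le r_1\}$, the metric $g_\eps$ is uniformly equivalent to $\varpi^*h+dr^2+f_\eps^2\vartheta^2$. Up to uniform constants, integrals there may therefore be computed first over the fibres and then over $R$. The disc $D(x,\rho)$ has area at most $C\rho^2$, and its boundary has length at most $C\rho$. The volume of $Y_\eps$ is bounded.

\begin{lem}\label{lem:scal}
The scalar curvature of $g_\eps$ is $2K_\eps+O(1)$. In particular, it is at least $-C$.
\end{lem}
\begin{proof}
The tensor $g-g_0$ is $O(r^2)$ and its derivative is $O(r)$. So $\lambda(r/\eps)(g-g_0)$ is bounded in $C^2$ and tends to zero in $C^0$. This bounds the curvature on $\{r\ge\eps\}$, where $K_\eps=0$.

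On $\{r\le\eps\}$, the projection to $R$ is a Riemannian submersion whose fibres are totally geodesic and have Gauss curvature $K_\eps$. O'Neill's formula gives
\[
\scal(g_\eps)=\scal(h)+2K_\eps-\tfrac12f_\eps^2|d\vartheta|^2 .
\]
Here $d\vartheta$ is pulled back from $R$, so it is bounded.
\end{proof}

\subsection{Cohomology classes}
Identify $H^2(Y;\bbR)$ with the invariant part of $H^2(X;\bbR)$ by $p^*$.

\begin{lem}\label{lem:forms}
\leavevmode
\begin{enumerate}
\item[(i)] Let $\zeta$ be a smooth, closed, invariant $2$-form on $X$. Its class is represented on $Y_\eps$ by a closed form $\zeta_\eps=O(1)$ that equals $\zeta$ on $\{r\ge2\eps\}$.
\item[(ii)] The class $[R_j]$ is represented by a closed form $\tau_{j,\eps}$ that is supported in $\{r\le\eps\}$, has integral one on the fibres over $R_j$, and satisfies
\[
\tau_{j,\eps}=\pi^{-1}K_\eps\,\nu+O(1)
\]
near $R_j$. Here $\nu=f_\eps\,dr\wedge\vartheta$ is a decomposable $2$-form of unit length.
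\end{enumerate}
\end{lem}
\begin{proof}
(i) The radial homotopy formula gives $\zeta=\varpi^*(\zeta|_R)+db$ on $N$, where $b$ is smooth and invariant and $|b|\le Cr$. Set
\[
\zeta_\eps=\varpi^*(\zeta|_R)+d\bigl(\lambda(r/\eps)b\bigr)
\]
on $N$. This form is uniformly bounded and cohomologous to $\zeta$. It is pulled back from $R$ on $\{r\le\eps\}$, so it is smooth on $Y_\eps$.

(ii) The orientation of $R_j$ fixes the sign of $\vartheta$. Near $R_j$ set
\[
\tau_{j,\eps}=-\pi^{-1}d\bigl((f_\eps'-1)\vartheta\bigr)=\pi^{-1}K_\eps\nu-\pi^{-1}(f_\eps'-1)\,d\vartheta ,
\]
and extend by zero. The fibre integral is one because $f_\eps'$ decreases from $2$ to $1$.
\end{proof}

\section{Analysis of spinors near the real locus}\label{sec:analysis}
Fix a spin\textsuperscript{c} structure on $Y$. Let $A$ be a spin\textsuperscript{c} connection on $(Y_\eps,g_\eps)$, let $F$ be the curvature of the induced connection on the determinant line, and let $\Phi$ be a section of $S^+$. We follow the conventions of \cite{Mor}. In particular, the Weitzenb\"ock formula reads
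\begin{equation}\label{eq:weitz}
D_A^*D_A\Phi=\nabla_A^*\nabla_A\Phi+\tfrac14\scal\,\Phi+\tfrac12F\cdot\Phi,
\end{equation}
where a decomposable $2$-form of unit length acts by an isometry.

\subsection{A Hardy inequality}
The following estimate is a version of the Hardy inequality for Aharonov-Bohm potentials \cite{LW}. Here the holonomy comes from the metric.

\begin{prop}\label{prop:hardy}
Fix numbers $\theta_j$ with $|\theta_j|<\frac12$, and write
\[
\frac{i}{2\pi}F=\sum_j\theta_j\tau_{j,\eps}+E .
\]
There is a constant $C$, independent of $\eps$, $A$ and $\Phi$, such that
\[
\int_{r\ge2\eps}\frac{|\Phi|^2}{r^2}\le C\Bigl(\|\nabla_A\Phi\|_2^2+\|\Phi\|_2^2+\min\bigl\{\|E\|_\infty^2\|\Phi\|_2^2,\ \|E\|_2^2\|\Phi\|_\infty^2\bigr\}\Bigr).
\]
\end{prop}
\begin{proof}
Let $\rho\ge2\eps$, and put $D=D(x,\rho)$ and $\gamma=\partial D$. The loop $\gamma$ lifts to a half circle in $X$. Its Levi-Civita holonomy is parallel transport along this half circle, followed by $d\iota$. This map does not depend on $\eps$. As $\rho\to0$ it converges, uniformly in $x$, to $\operatorname{diag}(1,1,-1,-1)$. Each of the two lifts of that rotation to $\mathrm{Spin}(4)$ acts on positive spinors with eigenvalues $\pm i$.

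Near $D$, the bundle $S^+$ is the tensor product of a spin bundle with a line bundle of curvature $F/2$. The holonomy of $A$ around $\gamma$ is therefore
\[
H=\exp\Bigl(i\pi\int_DE\Bigr)\,e^{i\pi\theta}H_0 ,
\]
where $H_0$ is the spin holonomy, $\theta=\theta_j$ on $R_j$, and $\theta=0$ on the nonorientable components. The eigenvalues of $e^{i\pi\theta}H_0$ converge to $e^{i\pi(\theta\pm1/2)}\ne1$. So there are $\mu>0$ and $r_2\in(0,r_1]$ such that
\[
|e^{i\pi\theta}H_0v-v|\ge\mu|v|\qquad\text{for all $v$, if }2\eps\le\rho\le r_2.
\]

For $y\in\gamma$ we have $|H\Phi(y)-\Phi(y)|\le\int_\gamma|\nabla_A\Phi|$. Hence
\[
\mu|\Phi(y)|\le\int_\gamma|\nabla_A\Phi|+\pi|\Phi(y)|\int_D|E| .
\]
Put $e(x)=\int_{D(x,r_2)}|E|^2$. Square the last inequality, apply Cauchy-Schwarz, and integrate over $y$ to obtain
\[
\int_\gamma\frac{|\Phi|^2}{\rho^2}\le C\int_\gamma|\nabla_A\Phi|^2+Ce(x)\int_\gamma|\Phi|^2 .
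\]
Now integrate over $\rho\in[2\eps,r_2]$ and $x\in R$. The last term is bounded by either entry of the minimum, since $e\le C\|E\|_\infty^2$ and $\int_Re\le C\|E\|_2^2$. The region $r\ge r_2$ contributes at most $C\|\Phi\|_2^2$.
\end{proof}

\subsection{The K\"ahler identity}
Pull $(A,\Phi)$ back to $\{r\ge2\eps\}\subset X$, where the metric is K\"ahler. Clifford multiplication by $\omega$ gives a parallel splitting
\[
S^+=L\oplus(L\otimes\Lambda^{0,2}),\qquad\Phi=(\alpha,\beta).
\]
If $B$ is the induced connection on the line bundle $L$, then \cite[Chapter~7]{Mor}
\[
D_A\Phi=\sqrt2\,(\delbar_B\alpha+\delbar_B^*\beta),\qquad \delbar_B^2=\tfrac12F^{0,2}.
\]
Since $\iota^*\omega=-\omega$, the involution exchanges the two summands. As $\Phi$ is pulled back from the quotient,
\begin{equation}\label{eq:swap}
|\beta|=|\alpha|\circ\iota .
\end{equation}
This symmetry also underlies Wang's theorem on free involutions.

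Choose an invariant cutoff function $u_\eps:X\to[0,1]$ that vanishes for $r\le2\eps$, equals one for $r\ge\sqrt\eps$, and satisfies $|du_\eps|\le C/(r|\log\eps|)$. One may take a smoothing of a function that is linear in $\log r$.

\begin{prop}\label{prop:kahler}
Let $(A,\Phi)$ range over a family of solutions to $D_A\Phi=0$ on $Y_\eps$, with $\eps\to0$. Suppose that $\|\nabla_A\Phi\|_2$ and $\int_{r\ge2\eps}|\Phi|^2/r^2$ are bounded. Then
\[
\int_Xu_\eps\Bigl(|\delbar_B\alpha|^2+\tfrac12\langle F^{0,2},\bar\alpha\beta\rangle\Bigr)\longrightarrow0 .
\]
\end{prop}
\begin{proof}
The Dirac equation and integration by parts give
\[
\int u_\eps|\delbar_B\alpha|^2=-\int\langle\delbar_B(u_\eps\delbar_B\alpha),\beta\rangle
=-\frac12\int u_\eps\langle F^{0,2},\bar\alpha\beta\rangle-\int\langle\delbar u_\eps\wedge\delbar_B\alpha,\beta\rangle .
\]
The last integral is at most
\[
\frac{C}{|\log\eps|}\int_{r\ge2\eps}|\nabla_A\Phi|\,\frac{|\Phi|}{r}\le\frac{C}{|\log\eps|}
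\]
in absolute value.
\end{proof}

\section{Vanishing of the monopole invariants}\label{sec:sw}
Following Witten \cite{Wit}, we perturb by a holomorphic form. Let $\Omega\ne0$ be a real holomorphic $2$-form and put $\zeta=\Re\Omega$. Consider the Seiberg-Witten equations on $(Y_\eps,g_\eps)$,
\begin{equation}\label{eq:sw}
D_A\Phi=0,\qquad F^+=q(\Phi)+i\zeta_\eps^+ ,
\end{equation}
for a spin\textsuperscript{c} structure with first Chern class $c$. On $\{r\ge2\eps\}\subset X$, the $(0,2)$-part of the second equation is
\begin{equation}\label{eq:02}
\bar\alpha\beta=2F^{0,2}-i\bar\Omega .
\end{equation}

\begin{thm}\label{thm:empty}
Suppose that $c\cdot[\zeta]\ge0$. For all sufficiently small $\eps$, the equations \eqref{eq:sw} have no solution, reducible or irreducible.
\end{thm}
\begin{proof}
Suppose that there are solutions for a sequence $\eps\to0$. The scalar curvature is bounded below and the perturbation is bounded. By \eqref{eq:weitz} and the maximum principle, $\|\Phi\|_\infty\le C$. Hence $\|F^+\|_\infty\le C$, and
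\[
\|F\|_2^2=2\|F^+\|_2^2-4\pi^2c^2\le C .
\]
Integrating \eqref{eq:weitz} against $\Phi$ gives $\|\nabla_A\Phi\|_2\le C$. Proposition~\ref{prop:hardy}, with all $\theta_j=0$, now gives
\begin{equation}\label{eq:hardy}
\int_{r\ge2\eps}\frac{|\Phi|^2}{r^2}\le C .
\end{equation}

We may therefore apply Proposition~\ref{prop:kahler}. The form $iF$ is real, and $\zeta$ is self-dual with no $(1,1)$-part. So \eqref{eq:02} implies
\[
\tfrac12\Re\langle F^{0,2},\bar\alpha\beta\rangle=|F^{0,2}|^2-\tfrac12\langle iF,\zeta\rangle .
\]
The set where $u_\eps\ne1$ has volume at most $C\eps$, and $F$ is bounded in $L^2$. Thus
\[
\int_Xu_\eps\langle iF,\zeta\rangle=2\int_{Y_\eps}iF\wedge\zeta_\eps+O(\sqrt\eps)=4\pi\,c\cdot[\zeta]+O(\sqrt\eps),
\]
where the cup product is evaluated on $Y$. We conclude that
\[
\int_Xu_\eps\bigl(|\delbar_B\alpha|^2+|F^{0,2}|^2\bigr)+2\pi\,c\cdot[\zeta]\longrightarrow0 .
\]
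All terms are nonnegative. Hence $F^{0,2}\to0$ in $L^2$ on $\{r\ge\delta\}$, for each $\delta>0$.

By \eqref{eq:02}, $|\Omega|\le\frac12|\Phi|^2+2|F^{0,2}|$. Divide by $r^2$, integrate over $\{r\ge\delta\}$, and let $\eps\to0$. Using \eqref{eq:hardy}, we find that $\int_{r\ge\delta}|\Omega|/r^2$ is bounded independently of $\delta$. Lemma~\ref{lem:unique} gives $\Omega=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sw}]
Suppose that $p_g\ge2$. Given a spin\textsuperscript{c} structure, one of $\pm\Omega$ satisfies the hypothesis of Theorem~\ref{thm:empty}. So some perturbed moduli space is empty, and the Seiberg-Witten invariant vanishes. Moreover, the monopole map of \cite{BF} misses a point fixed by the circle action, so it is equivariantly null-homotopic.

Now let $Y$ have a symplectic form $\omega_Y$ with canonical class $K$. By Taubes' theorem \cite{Tau}, the canonical spin\textsuperscript{c} structure, for which $c=-K$, has invariant $\pm1$ if $b^+>1$. So $b^+(Y)=1$. In this case Taubes' theorem gives the value $\pm1$ in one chamber. It is the chamber of perturbations $i\eta$ for which the self-dual harmonic part of $2\pi c+\eta$ lies in the component of the positive cone that does not contain $[\omega_Y]$.

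Choose the sign of $\Omega$ so that $[\zeta]$ lies in that component. We have $\|\zeta_\eps^-\|_2\le C\eps$, so the self-dual harmonic line of $g_\eps$ converges to the line spanned by $[\zeta]$. If $-K\cdot[\zeta]\ge0$, then \eqref{eq:sw} lies in Taubes' chamber for small $\eps$, which contradicts Theorem~\ref{thm:empty}. Put $w=-[\zeta]$. We have shown that $K\cdot w<0$ for every symplectic form whose class lies in the same component as $w$.

Blow down to a minimal model, and write $K=K_0+\sum E_k$. If $Y$ is not rational or ruled, Liu's theorem \cite{Liu} gives $K_0^2\ge0$ and $K_0\cdot[\omega_Y]\ge0$. As $b^+=1$, it follows that $K_0\cdot w\ge0$. The reflection in each exceptional class $E_k$ is induced by a diffeomorphism and preserves the components of the positive cone. After pulling back $\omega_Y$ by such diffeomorphisms, we may assume that $E_k\cdot w\ge0$ for all $k$. Then $K\cdot w\ge0$, a contradiction.
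\end{proof}

\section{The signature inequality}\label{sec:index}
\subsection{Harmonic spinors}
\begin{proof}[Proof of Theorem~\ref{thm:index}]
Let $\zeta$ be the harmonic representative on $X$ of $p^*(c-\sum\theta_j[R_j])$. It is invariant and of type $(1,1)$. Choose a spin\textsuperscript{c} structure with Chern class $c$. By Lemma~\ref{lem:forms}, it has a connection $A=A_\eps$ on $Y_\eps$ with
\[
\frac i{2\pi}F=\sum_j\theta_j\tau_{j,\eps}+\zeta_\eps .
\]
The index of $D_A:\Gamma(S^+)\to\Gamma(S^-)$ is $(c^2-\sigma(Y))/8$. It therefore suffices to show that this operator is injective for small $\eps$. Suppose instead that, for a sequence $\eps\to0$, there are spinors $\Phi=\Phi_\eps$ with $D_A\Phi=0$ and $\|\Phi\|_2=1$.

\emph{Uniform bounds.}
Near $R_j$ we have $F=-2i\theta_jK_\eps\nu+O(1)$. By Lemma~\ref{lem:scal}, the zeroth-order term in \eqref{eq:weitz} is at least
\[
\bigl(\tfrac12-|\theta_j|\bigr)K_\eps-C\ge-C .
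\]
The bound $-C$ holds elsewhere as well. So $\|\nabla_A\Phi\|_2\le C$. Proposition~\ref{prop:hardy}, with $E=\zeta_\eps$, shows that \eqref{eq:hardy} holds.

\emph{No concentration along $R$.}
By \eqref{eq:hardy}, the integral of $|\Phi|^2$ over $\{2\eps\le r\le\delta\}$ is at most $C\delta^2$. After rescaling by $1/\eps$, the discs $D(x,3\eps)$ are uniformly bi-Lipschitz to a fixed disc. The Poincar\'e inequality on that disc and Kato's inequality give
\[
\int_{r\le2\eps}|\Phi|^2\le C\int_{2\eps\le r\le3\eps}|\Phi|^2+C\eps^2\|\nabla_A\Phi\|_2^2\le C\eps^2 .
\]
Consequently there is $\delta>0$ such that, for all small $\eps$,
\begin{equation}\label{eq:mass}
\int_{r\ge\delta}|\Phi|^2\ge\tfrac12 .
\end{equation}

\emph{The limit.}
Let $U$ be a ball with compact closure in $X\setminus R$. For small $\eps$, the metric on $U$ is $g$ and $F=-2\pi i\zeta$. After a gauge transformation, $A|_U$ is thus independent of $\eps$. By elliptic estimates, a subsequence of the spinors converges smoothly on compact subsets of $U$. Cover $X\setminus R$ by countably many such balls and pass to a diagonal subsequence.

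We now write $(\alpha,\beta)$ for the local limits. The functions $|\alpha|$ and $|\beta|$ and the $(2,0)$-form $\psi=\alpha\bar\beta$ are gauge invariant, so they are defined on all of $X\setminus R$.

Since $F^{0,2}=0$ on $\{r\ge2\eps\}$, Proposition~\ref{prop:kahler} gives $\delbar_B\alpha=0$. Then $\delbar_B^*\beta=0$ by the Dirac equation. In other words, $\alpha$ and $\bar\beta$ are holomorphic sections of $L$ and $K_X\otimes L^{-1}$. So $\psi$ is holomorphic. By \eqref{eq:hardy} and Fatou's lemma, $\int|\psi|/r^2<\infty$. Lemma~\ref{lem:unique} gives $\psi=0$.

As $X\setminus R$ is connected, one of $\alpha$ and $\beta$ vanishes identically. By \eqref{eq:swap}, so does the other. This contradicts \eqref{eq:mass}.
\end{proof}

\subsection{Spin quotients}
The next lemma is standard, and we include a proof for completeness.

\begin{lem}\label{lem:spin}
If $H_1(X;\bbZ/2)=0$ and $R$ is connected and characteristic, then $Y$ is spin.
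\end{lem}
\begin{proof}
Since $R$ is characteristic, $X\setminus R$ has a spin structure that does not extend across $R$. Two such structures differ by a class in $H^1(X\setminus R;\bbZ/2)$ that vanishes on the meridian. Such a class extends over $X$ and is zero. The spin structure is therefore unique, and $\iota$ lifts to it.

Let $U\subset Y$ be a small ball centred on $R$, and pull its spin structure back to $p^{-1}(U)\setminus R$. In the notation of Proposition~\ref{prop:hardy}, the holonomy around a small meridian is $H_0^2$, which is close to $-1$. So this pull-back does not extend across $R$, and it is isomorphic to the restriction of our spin structure. It carries a tautological lift of $\iota$ of order two.

Choose the global lift that agrees with the tautological one. It has order two, because $X\setminus R$ is connected. The quotient is a spin structure on $Y\setminus R$ that extends over $U$. As $R$ is connected, it extends over $Y$.
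\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spin}]
Apply Theorem~\ref{thm:index} with $c=0$ and all $\theta_j=0$. Then use \eqref{eq:top} and Lemma~\ref{lem:spin}.
\end{proof}

\begin{cor}\label{cor:harnack}
Suppose that $R\ne\emptyset$ and $Y$ is spin.
\begin{enumerate}
\item[(i)] If $p_g\le15$, then $\chi(R)=\sigma(X)$.
\item[(ii)] If $H_1(X;\bbZ/2)=0$, then $R$ has at most $p_g+1$ components.
\end{enumerate}
\end{cor}
\begin{proof}
(i) We have $0\le\sigma(Y)\le b^+(Y)=p_g$, and $16$ divides $\sigma(Y)$ by Rokhlin's theorem.

(ii) The total mod $2$ Betti number of $R$ is $4b_0(R)-\chi(R)$. By Smith's inequality, this is at most $2+b_2(X)$. Thus
\[
4b_0(R)\le2+b_2(X)+\sigma(X)=2+2b^+(X)=4p_g+4.\qedhere
\]
\end{proof}

\section{Foam evaluation}\label{sec:foam}
Let $C=\{P=0\}$ be a nonsingular real plane curve of degree $2k$ with real points. Let $X$ be the double plane $\{z^2=P(x)\}$, for which $p_g=\frac12(k-1)(k-2)$. The Klein four group acts on $X$ through the covering involution $t$ and the two real structures
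\[
\iota_\pm(x,z)=(\bar x,\pm\bar z).
\]
The quotient is the bifold $(S^4,\Sigma_C)$. The real locus of $\iota_\pm$ lies over $B_\pm$, and $Y_\pm=X/\iota_\pm$ is the double cover of $S^4$ branched along $\mathfrak A_\mp$.

Recall that a \emph{$1$-set} of a foam is a set of facets that contains exactly one of the three facets at each seam. The remaining facets form a closed surface. Li's evaluation uses the double cover of $S^4$ along that surface, regarded as a bifold singular over the $1$-set. It pairs cohomology classes with the moduli space of monopoles fixed by a conjugate-linear lift of the covering involution. It is defined when the anti-invariant part of $H^+$ has dimension greater than one. An embedded surface is evaluated using the empty $1$-set.

The foam $\Sigma_C$ has three $1$-sets, given by $C/\conj$, by $B_+$ and by $B_-$. The first has double cover $\CP^2$, so its evaluation is not defined. The other two have the bifolds $X/\iota_\pm$ as their double covers.

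\begin{proof}[Proof of Theorem~\ref{thm:foam}]
Here $p_g\ge3$. Let $\iota=\iota_\pm$, and choose $g$ invariant under the Klein four group. The involution $t$ acts by $-1$ on holomorphic $2$-forms. The constructions of Section~\ref{sec:smooth} are natural under isometries. So $g_\eps$ is $t$-invariant and $t^*\zeta_\eps=-\zeta_\eps$, as required of a perturbation in the real theory. By Theorem~\ref{thm:empty}, for a suitable sign of $\Omega$ the whole moduli space on $Y_\pm$ is empty. This proves the statement for the Arnold surfaces.

For the foam, we choose $\Omega$ more carefully. Let $\Omega_0,\Omega_1$ be independent real holomorphic forms. Their ratio $v=\Omega_1/\Omega_0$ is real on $R$, and it is not locally constant there. Choose $x\in R$ with $\Omega_0(x)\ne0$ and $d(v|_R)_x\ne0$, and set $\Omega=\pm(\Omega_1-v(x)\Omega_0)$. The restriction of $|\Omega|$ to $R$ is then not differentiable at $x$.

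Fix a bifold spin\textsuperscript{c} structure, and choose the sign so that its Chern class pairs nonnegatively with $\zeta=\Re\Omega$. A bifold monopole with perturbation $i\zeta$ is a smooth monopole on $X$ that satisfies \eqref{eq:swap} and \eqref{eq:02}. The integral identity in the proof of Theorem~\ref{thm:empty} now holds with no cutoff and no error term, and gives $F^{0,2}=0$. Hence $|\Omega|=|\alpha||\beta|$. On $R$ this equals the smooth function $|\alpha|^2$, a contradiction. So the moduli space is again empty.
\end{proof}

\section{Examples}\label{sec:examples}
\begin{exmp}[Surfaces in $\RP^3$]
A nonsingular surface $X\subset\CP^3$ of degree $d$ is simply connected, with
\[
\sigma(X)=\tfrac13d(4-d^2),\qquad p_g=\tbinom{d-1}{3}.
\]
For even $d$, the real locus is characteristic if it is zero in $H_2(X;\bbZ/2)$. For odd $d$, it is characteristic if it is homologous mod $2$ to a plane section. Suppose that $R$ is connected and characteristic. By Theorem~\ref{thm:spin}, its first mod $2$ Betti number is at least $\frac13d(d^2-4)+2$. For $d\le6$, equality holds by Corollary~\ref{cor:harnack}.

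For $d=5$ this gives $\chi(R)=-35$ and excludes the value $-3$. For $d=6$ it gives $\chi(R)=-64$ and excludes the values $-32$ and $0$. In the three excluded cases, $Y$ would have the intersection form of
\[
K3\,\#\,(S^2\times S^2),\qquad K3\,\#\,7(S^2\times S^2),\qquad 2K3\,\#\,4(S^2\times S^2),
\]
respectively. So no theorem on the intersection forms of smooth spin manifolds rules them out.
\end{exmp}

\begin{exmp}[$K3$ surfaces]\label{ex:k3}
Let $X$ be a real $K3$ surface. As in \cite{Don}, a hyperk\"ahler rotation makes $\iota$ holomorphic. If $R\ne\emptyset$, then $Y$ is a rational surface and $R\in|-2K_Y|$. The class $c=-K_Y=\frac12\sum[R_j]$ satisfies $c^2=\sigma(Y)+8$. So Theorem~\ref{thm:index} fails if we allow $|\theta_j|=\frac12$.

If $R=\emptyset$, then $Y$ is an Enriques surface. Its canonical class $c$ is torsion, and $c^2=0>-8=\sigma(Y)$. So the theorem also fails without real points.
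\end{exmp}

\begin{exmp}[A real symplectic manifold]\label{ex:symp}
We construct a closed symplectic $4$-manifold with an anti-symplectic involution that has fixed points, and whose quotient is spin of signature $-48$.

Let $Z=\CP^2\#49\overline{\CP}{}^2$, and let $G\subset Z$ be a smooth fibre of a generic pencil of plane septics. The surface $G$ is symplectic and characteristic, and $G\cdot G=0$. So the exterior $Z^\circ=Z\setminus(G\times\mathring D^2)$ is spin. Let $\mathfrak t$ be the induced spin structure on $G\subset\partial Z^\circ$. By Rokhlin's congruence \cite{FK}, its Arf invariant is
\[
\tfrac18\bigl(\sigma(Z)-G\cdot G\bigr)=-6\equiv0\pmod 2 .
\]

Choose an orientation-reversing involution $a$ of $G$ with fixed points. The space
\[
M=\bigl(G\times[-1,1]\bigr)/(a,-1)
\]
is a compact orientable $3$-manifold with boundary $G$. It is spin, and a spin structure on it restricts to one of Arf invariant zero on $G$. Diffeomorphisms of $G$ act transitively on such spin structures. After conjugating $a$, we may therefore assume that $\mathfrak t$ extends over $M$. By Moser's theorem, we may also assume that $a$ reverses the area form.

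Give a neighbourhood $G\times D^2$ the product symplectic form. Let $b$ be an involution of the open punctured disc that preserves the angle and reverses the area form. Glue $(Z\setminus G,\omega_Z)$ to $(Z\setminus G,-\omega_Z)$ by the map $a\times b$. The result is a closed symplectic manifold $X$ of signature $-96$. Exchanging the two copies is an anti-symplectic involution, whose fixed set $\operatorname{Fix}(a)\times S^1$ is a union of tori. The quotient is
\[
Y=Z^\circ\cup(M\times S^1).
\]
Every spin structure on $G\times S^1$ that restricts to $\mathfrak t$ extends over $M\times S^1$. So $Y$ is spin, while $\chi(R)=0>\sigma(X)$. By Theorem~\ref{thm:spin}, this involution is not conjugate, by an orientation-preserving diffeomorphism, to a real structure on any K\"ahler surface.
\end{exmp}

\section{Remarks}\label{sec:remarks}
\subsection{Real curves}
The injectivity of the Dirac operator in Section~\ref{sec:index} has a classical relative in complex dimension one. On a real curve that is separated by its real locus, the theta function has no zero on a distinguished real torus in the Jacobian; see \cite{Vin}. Orevkov \cite{Ore} used Abel's theorem to find restrictions on the complex orientations of real plane curves that fail for pseudoholomorphic curves. Theorem~\ref{thm:spin} and Example~\ref{ex:symp} give a similar distinction for surfaces.

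\subsection{Limits of the method}
Our argument concerns only positive spinors. It gives no information on the Seiberg-Witten invariants of $Y$ with the opposite orientation, and the examples of \cite{FS} show that negative harmonic spinors can exist. We do not determine the diffeomorphism type of $Y$ or the isotopy class of an Arnold surface. Nor do we address the part of the programme in \cite{Li} that concerns Tait colourings.

\end{document}
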